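\documentclass{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Kbar}{\overline{\mathcal{K}}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Op}{\mathcal{O}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\FM}{\mathrm{FM}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{Completeness of configuration space integrals for embeddings of manifolds in Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}
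\maketitle

\begin{abstract}
We prove that configuration space integrals detect the whole real homotopy type of the space of embeddings modulo immersions of a compact or long $j$-manifold in $\R^n$, for $j\geq2$ and $n-j\geq3$. They also separate its components up to finite ambiguity. In codimension two they give exactly the real invariants of the Taylor tower. For long embeddings $\R^j\to\R^n$ we twist the Gauss map so that every hidden face vanishes, which gives a cochain map on undecorated graphs of Bott--Cattaneo--Rossi type with any number of loops. When $n-j\geq3$, this map identifies the hairy graph cohomology in every positive degree with the dual of the corresponding homotopy group.
\end{abstract}

\section*{Introduction}

Let $\mathcal{K}_{n,j}$ be the space of \textit{long embeddings}, that is, of embeddings $\R^j\to\R^n$ which are standard near infinity. The homotopy fiber of its inclusion into the corresponding space of immersions is the space $\Kbar_{n,j}$ of \textit{long embeddings modulo immersions}. We assume throughout that $j\geq2$ and $n-j\geq2$.

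Graphs enter the study of these spaces in two ways. The first is homotopy theoretic. Arone and Turchin \cite{AT} and Fresse, Turchin and Willwacher \cite{FTW1} identified the rational homotopy groups of $\Kbar_{n,j}$, for $n-j\geq3$, with the homology of the hairy graph complex. Their proof passes through the Taylor tower $\Kbar_{n,j}\to T_k\Kbar_{n,j}$ and a chain of resolutions, and it gives no formula for the class of a given family of embeddings. In \cite{FTW2} the method is extended to manifolds which immerse in $\R^{n-2}$. There it yields a finite-to-one invariant of components, and the authors suggest that this invariant should be expressible by configuration space integrals.

Such integrals are the second way. Bott \cite{Bot}, Cattaneo and Rossi \cite{CR}, Sakai \cite{Sak} and Sakai and Watanabe \cite{SW} attached differential forms on $\mathcal{K}_{n,j}$ to graphs with two kinds of edges. This approach meets two problems. One is that Stokes' formula has terms from \textit{hidden faces}, which are not known to vanish beyond one loop. Yoshioka \cite{Yos2} absorbed these terms into a complex of decorated graphs, and obtained a cochain map for $j\geq3$, and up to three loops for $j=2$. He also showed that the undecorated, or \textit{plain}, graph complex $PGC_{n,j}$ has the same cohomology as the hairy graph complex.

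The other problem is to determine what the integrals detect. The known answers come from pairing with cycles built by hand. They cover graphs with at most one loop \cite{Sak,SW}, uni-trivalent graphs with two or three loops (Yoshioka \cite{Yos1,Yos3}), and certain uni-trivalent graphs with more loops (Irikura \cite{Iri}).

\medskip
In this paper we show that in codimension at least three the integrals detect everything, in all degrees and for all source manifolds. We first state the result for long embeddings. We replace $\Kbar_{n,j}$ by a weakly equivalent space and use a twisted Gauss map on the dashed edges; see Definitions \ref{model} and \ref{gauss}.

\begin{theorem}[Sections \ref{plainsection} and \ref{longsection}]\label{long}
Let $j\geq2$ and $n-j\geq2$.
\begin{itemize}
\item[(1)] The twisted integrals form a cochain map $I:PGC_{n,j}\to\Omega_{dR}(\Kbar_{n,j})$.
\item[(2)] For $i\geq1$ and any base point, the pairing $(h,x)\mapsto\int_xI(h)$ of $H^i(PGC_{n,j})$ with $\pi_i\Kbar_{n,j}$ is induced by an isomorphism
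\[
H^i(PGC_{n,j})\cong\colim_k\Hom(\pi_iT_k\Kbar_{n,j},\R).
\]
\item[(3)] Let $n-j\geq3$. Then the pairing of $H^i(PGC_{n,j})$ with $\pi_i\Kbar_{n,j}\otimes\R$ is perfect for all $i\geq1$, and $I$ maps $\Sym\,H^{>0}(PGC_{n,j})$ isomorphically onto the real cohomology ring of the unknot component. The invariants given by $H^0(PGC_{n,j})$ separate the components up to finite ambiguity.
\end{itemize}
\end{theorem}

This is deduced from a theorem on arbitrary manifolds. Let $M$ be a $j$-manifold which is compact or has one standard end, and let $\Kbar(M)$ be the homotopy fiber of $\mathrm{Emb}(M,\R^n)\to\mathrm{Imm}(M,\R^n)$ over any immersion. We define a commutative dg algebra $\G(M)$ spanned by pairs of a graph and a form on a configuration space of $M$. Write $\langle\G(M)\rangle$ for its Sullivan realization.

\begin{theorem}[Theorems \ref{cochain} and \ref{main}]\label{intromain}
Configuration space integrals form a map of dg algebras $I:\G(M)\to\Omega_{dR}(\Kbar(M))$. If $n-j\geq3$, the adjoint map
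\[
\Kbar(M)\longrightarrow\langle\G(M)\rangle
\]
is finite-to-one on $\pi_0$, and it induces an isomorphism $\pi_i\Kbar(M)\otimes\R\cong\pi_i\langle\G(M)\rangle$ for every $i\geq1$ and every base point. If $n-j=2$, then $\G(M)$ is a model of the Taylor tower of $\Kbar(M)$, in the sense of Theorem \ref{main}(1).
\end{theorem}

Here $\pi_1\otimes\R$ means the real Malcev completion. No assumption is made on the tangent bundle of $M$ or on the normal bundle of the immersion.

The proof constructs no cycles. We twist the Gauss map by the regular homotopy that a point of $\Kbar(M)$ carries. The hidden faces then become independent of the embedding, so they can be put into the differential of $\G(M)$. The resulting algebra is natural for open subsets of $M$. On a union of balls the theorem reduces to Kontsevich's computation of the cohomology of configuration spaces. We show that $\G(M)$ is the homotopy colimit of its values on such unions in the category of commutative dg algebras. Working with algebras lets us use the convergence of the tower of spaces, which holds for $n-j\geq3$, instead of a homological tower, which would need $n>2j+1$. For $M=\R^j$, a Gaussian integral shows that all hidden faces vanish, and $\G(M)$ reduces to plain graphs.

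Several ingredients have precedents. Propagators depending on a parallelization are used in \cite{Les,Let}, and hidden faces are organized into a dg algebra in \cite{Yos2}. Vanishing on a linear subspace underlies the relative formality theorems of \cite{LV,TW}. The identity in Lemma \ref{square} is known from quantum field theory \cite{BaG,WW}, and its Pfaffian interpretation from \cite{BH}. The local-to-global argument follows the pattern of factorization homology \cite{AF}. For one-dimensional sources, Voli\'c \cite{Vol} extended Bott--Taubes integrals to the Taylor tower, and \cite{KKV} proves that the integrals give the cohomology of spaces of braids. Real graph models for embedding calculus are studied in \cite{Wil}.

Two questions are not settled here. In codimension two we do not determine which classes of the tower come from embeddings. We also do not decide whether the untwisted integrals form a cochain map on $\mathcal{K}_{n,j}$.

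\medskip
Section \ref{prelim} introduces our model of the embedding space and collects the results we quote. Section \ref{construction} proves the vanishing lemma and constructs $\G(M)$ and $I$. Section \ref{completeness} proves the two theorems.

\tableofcontents

\section{Preliminaries for configuration space integrals}\label{prelim}

Coefficients are real. A space of smooth maps is regarded as the simplicial set of smooth families over simplices. A form on it is a compatible choice of smooth forms on its simplices. We write $[k]=\{1,\dots,k\}$.

\subsection{The space of embeddings modulo immersions}

\begin{notation}
Let $M$ be a smooth $j$-manifold, possibly with boundary, disconnected or non-orientable, of one of two kinds. Either $M$ is compact, and we put $M_\infty=\emptyset$. Or $M$ is \textit{long}: its interior contains a copy $M_\infty$ of $\{x\in\R^j\mid|x|\geq1\}\subset\R^n$ as a closed subset, and $M\setminus\Int M_\infty$ is compact.

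We fix a \textit{formal immersion} $\varphi:TM\to\R^n$. This is a smooth map which is linear and injective on each tangent space and standard over $M_\infty$. A \textit{piece} is either $M$ or a closed subset $P\subset\Int M$ which is a codimension zero submanifold with $M_\infty\subset\Int P$.
\end{notation}

For a piece $P$, let $\Kbar(P)$ be the space of embeddings $f:P\to\R^n$, standard on $M_\infty$, together with a path of formal immersions from $\varphi$ to $df$. By Smale--Hirsch theory this is the homotopy fiber of the map from embeddings to immersions. For $M=\R^j$ with the standard $\varphi$, the space $\Kbar(M)$ is equivalent to $\Kbar_{n,j}$.

\begin{definition}\label{model}
Let $\mathcal{T}$ be the contractible space of smooth homotopies $\tau_s:\R^n\to GL_n(\R)$, $s\in[0,1]$, such that $\tau_s(y)=1$ if $s=0$, if $y\in M_\infty$, or if $|y|$ is large (uniformly on each simplex). Let $\E(P)$ be the space of pairs $(f,\tau)$, with $f$ as above and $\tau\in\mathcal{T}$, such that
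\[
\tau_1(f(x))\circ\varphi_x=df_x\qquad\text{for all }x\in P.
\]
\end{definition}

\begin{lemma}\label{modellemma}
The map $\E(P)\to\Kbar(P)$ sending $(f,\tau)$ to $f$ with the path $s\mapsto\tau_s(f(x))\varphi_x$ is a weak equivalence, natural in $P$.
\end{lemma}

\begin{proof}
Take a family in $\Kbar(P)$ over a disk, lifted to $\E(P)$ over a collar of the boundary. The map $h\mapsto h\varphi_x$ from $GL_n(\R)$ to the injective maps $T_xP\to\R^n$ is a fiber bundle, depending smoothly on $x$. The covering homotopy theorem therefore extends the given lift along $f(P)$, with value $1$ for $s=0$ and on $M_\infty$. This homotopy starts at the constant map and is defined on a closed submanifold. The homotopy extension property extends it to $\R^n$ with compact support, relative to the boundary of the disk.
\end{proof}

\subsection{The Taylor tower}

Let $\Op$ be the poset of open subsets of $\Int M$ containing $M_\infty$. For $U\in\Op$, let $\Op_k(U)$ consist of the $V\subset U$ which are disjoint unions of an open collar neighborhood of $M_\infty$ and at most $k$ open balls. Put $\Op_\infty(U)=\bigcup_k\Op_k(U)$, and omit $U$ when $U=\Int M$. For a contravariant functor $F$ from $\Op$ to spaces, set
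\[
T_kF(U)=\holim_{V\in\Op_k(U)}F(V).
\]
Put $Y(U)=\holim_{P\subset U}\E(P)$. Since $U$ is an increasing union of pieces, $Y$ is equivalent to the usual functor of embeddings modulo immersions, and $Y(\Int M)\simeq\E(M)$. We write $T_k\Kbar(M)=T_kY(\Int M)$.

\begin{theorem}[{\cite[Sections 3, 4, 10]{Wei}, \cite{GW,GK}}]\label{calculus}
Suppose that $F$ takes isotopy equivalences in $\Op_k$ to weak equivalences.
\begin{itemize}
\item[(1)] The map $F\to T_kF$ is a weak equivalence on $\Op_k$.
\item[(2)] If $Z_0,\dots,Z_k$ are disjoint closed subsets of $U$ which miss $M_\infty$, then $T_kF(U)$ is the homotopy limit of the spaces $T_kF(U\setminus\bigcup_{i\in J}Z_i)$ over the nonempty $J\subset\{0,\dots,k\}$.
\item[(3)] If $M$ is built from a collar of $M_\infty$ with handles of index at most $n-3$, then the connectivity of $\Kbar(M)\to T_k\Kbar(M)$ tends to infinity with $k$.
\end{itemize}
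\end{theorem}

\subsection{Graphs and configuration spaces}\label{faces}

\begin{definition}\cite{Kon1,LV}
For $m\geq2$ and a finite set $B$, the complex $D_m(B)$ is spanned by graphs with external vertex set $B$ and internal vertices of valence at least three, in which every component has an external vertex. Graphs with a loop edge or a double edge are zero. Edges have degree $m-1$ and internal vertices have degree $-m$. They are ordered up to the Koszul sign, and reversing an edge gives the sign $(-1)^m$. The differential $\delta$ is the signed sum of the contractions of edges with an internal end.

For $m=n$ we call external vertices \textit{black}, internal vertices \textit{white}, and edges \textit{dashed}.
\end{definition}

Let $\FM_m(S)$ be the Fulton--MacPherson compactification of the space of configurations of a finite set $S$ in $\R^m$, modulo translations and dilations. For a graph $\gamma$ on $S$ without loop edges, let $\omega_\gamma$ be the product, over the edges, of the pullbacks of the round unit volume form of $S^{m-1}$ by the direction maps.

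\begin{theorem}[{\cite{Kon1}, \cite[Lemma 6.6]{Kon2}, \cite[Chapters 8, 9]{LV}}]\label{kontsevich}
Let $m\geq2$.
\begin{itemize}
\item[(1)] For $|S|\geq2$, the integral $\int_{\FM_m(S)}\omega_\gamma$ is $\pm1$ if $\gamma$ has two vertices and one edge, and is $0$ otherwise.
\item[(2)] Integration of $\omega_\Gamma$ over the internal vertices is a quasi-isomorphism $D_m(B)\to\Omega_{dR}(\Conf_B(\R^m))$.
\end{itemize}
\end{theorem}

For $U\in\Op$, let $U^+$ be the manifold $U\cup\{\infty\}$ if $M$ is long, and $U$ otherwise. Let $C_B(U)$ be the real blow-up of $(U^+)^B$ along all diagonals and all loci where points equal $\infty$. It is a manifold with corners with interior $\Conf_B(U)$, and it is proper over $(U^+)^B$.

Let $f$ be an embedding of a piece with interior $U$. The Bott--Taubes space $C_{B,W}(f)$ is the analogous compactification of the configurations of black points $B$ in $f(U)$ and white points $W$ in $\R^n$. It is a manifold with corners, proper over $C_B(U)$, and it varies smoothly with $f$ \cite[Appendix]{BT}, \cite{Sak}.

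To describe its faces, let $L\subset\R^n$ be a $j$-plane and let $S$ be a set of black and white vertices. Let $F_L(S)$ be the compactified space of configurations of $S$ in $\R^n$ whose black points lie in a translate of $L$, modulo translations and dilations. If $S$ has at most one black vertex, then $F_L(S)=\FM_n(S)$. The faces of codimension one are the following.
\begin{itemize}
\item A subset $S\subset B\sqcup W$ with $|S|\geq2$ collides. The face fibers over the configuration space in which $S$ is replaced by one vertex. If $S$ meets $B$, this vertex is black, say at $x$, and the fiber is $F_{df(T_xM)}(S)$. Otherwise the vertex is white and the fiber is $\FM_n(S)$.
\item A nonempty subset $S$ escapes to infinity, where $S\subset W$ if $M$ is compact. The face is the product of the configuration space of the other vertices with $F_{\R^j}(S\sqcup\{\ast\})$. Here $\ast$ is a black vertex which stands for all the points left behind.
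\end{itemize}
The faces of $C_B(U)$ are the case $W=\emptyset$.

\subsection{Real completions}

By a \textit{cdga} we mean a unital, $\mathbb{Z}$-graded, commutative dg algebra, with the model structure of \cite{Hin}. Let $\widetilde A$ be a functorial cofibrant replacement of $A$, and put
\[
\langle A\rangle=\Hom(\widetilde A,\Omega_{dR}(\Delta^\bullet)).
\]
This is the derived mapping space from $A$ to $\R$, so it takes homotopy colimits to homotopy limits. A cdga map $A\to\Omega_{dR}(X)$ gives an adjoint map $X\to\langle A\rangle$.

A point $\varepsilon\in\langle A\rangle$ is an augmentation of $\widetilde A$. Let $Q_\varepsilon A$ be its complex of indecomposables. There are natural isomorphisms
\begin{equation}\label{pi}
\pi_i(\langle A\rangle,\varepsilon)\cong H^i(Q_\varepsilon A)^\vee\qquad(i\geq1).
\end{equation}
For $i=1$ the right side is a pronilpotent Lie algebra with the Baker--Campbell--Hausdorff product, its bracket being dual to the quadratic part of the differential \cite{Get,Ber}.

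\begin{definition}
A map $X\to\langle A\rangle$ is a \textit{real completion} if it has the following properties.
\begin{itemize}
\item[(a)] The components of $X$ are nilpotent, with finitely generated homotopy groups.
\item[(b)] It induces isomorphisms $\pi_iX\otimes\R\to\pi_i\langle A\rangle$ for all $i\geq1$ and all base points of $X$.
\item[(c)] It has finite fibers on $\pi_0$. We do not require it to be onto.
\end{itemize}
\end{definition}

If $X$ is simply connected and of finite type, then $X\to\langle\Omega_{dR}(X)\rangle$ is a real completion \cite{Sul}. The next lemma is a version of Sullivan's finiteness argument.

\begin{lemma}\label{pullback}
Let $X_1\to X_0\leftarrow X_2$ be spaces and $A_1\leftarrow A_0\to A_2$ be cdgas, with compatible real completions $X_i\to\langle A_i\rangle$. Then the map from the homotopy pullback $X$ to the realization of the homotopy pushout $A$ is a real completion.
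\end{lemma}

\begin{proof}
Components of a homotopy pullback of nilpotent spaces are nilpotent. On finitely generated nilpotent groups, Malcev completion is exact and preserves pullbacks; see \cite[Chapters 4, 5]{MP}. Thus (a) and (b) follow by the five lemma from the Mayer--Vietoris sequence of homotopy groups, which ends with
\[
\pi_2X_1\times\pi_2X_2\to\pi_2X_0\to\pi_1X\to\pi_1X_1\times_{\pi_1X_0}\pi_1X_2\to1.
\]

A fiber of $\pi_0X\to\pi_0\langle A\rangle$ lies over finitely many elements of $\pi_0X_1\times\pi_0X_2$. Over one of them, the components of $X$ are the orbits of $H=\pi_1X_1\times\pi_1X_2$ on $N=\pi_1X_0$. The action is $x\mapsto p(h)xq(h)^{-1}$ for homomorphisms $p,q:H\to N$. The same description holds for $\langle A\rangle$ with the completed groups. We show that the map on orbits has finite fibers, by induction on the nilpotency class of $N$.

Let $Z$ be the center of $N$. By induction, a fiber projects to finitely many orbits in $N/Z$. The stabilizer $H'$ of a coset $xZ$ is the equalizer of $x^{-1}px$ and $q$ as maps to $N/Z$. The orbits over the orbit of $xZ$ are the elements of the cokernel $C$ of the homomorphism
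\[
H'\to Z,\qquad h\mapsto x^{-1}p(h)xq(h)^{-1}.
\]
Completion preserves equalizers and is exact, so the corresponding real orbits form $C\otimes\R$. The kernel of $C\to C\otimes\R$ is finite, which proves (c).
\end{proof}

\section{Construction of the cochain map}\label{construction}

\subsection{A vanishing lemma}

\begin{lemma}\label{vanishing}
Let $S$ consist of a nonempty set $A$ of black vertices and a set $W$ of white vertices, with $|S|\geq2$. Let $\gamma$ be a graph on $S$ without loop edges. Let $\beta$ be a form on $F_L(S)$ pulled back from $F_L(A)$, which is a point if $|A|=1$. Then
\[
\int_{F_L(S)}\beta\wedge\omega_\gamma=0,
\]
unless $W=\emptyset$ and $\gamma$ has no edges, or $\gamma$ consists of one black vertex, one white vertex and one edge.
\end{lemma}

The proof uses the following identity.

\begin{lemma}\label{square}
Let $\partial:\R^W\to\R^E$ be an injective linear map with $r=|E|-|W|>0$. Let $a$ be a diagonal $E\times E$ matrix of positive functions on a manifold $Z$. Pull back the form $e^{-|v|^2}\bigwedge_{e\in E}dv_e$ by the map $Z\times\R^W\to\R^E$, $(z,u)\mapsto a(z)\partial u$. Then its fiber integral $\alpha\in\Omega^r(Z)$ satisfies $\alpha\wedge\alpha=0$.
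\end{lemma}

\begin{proof}[Proof of Lemma \ref{vanishing}]
Suppose that a component of $\gamma$ has no black vertex. Translating it preserves the black points and all edge directions. Some such translation is a nonzero tangent vector of $F_L(S)$, so the integrand has no part of top degree. The same holds if $|S|\geq3$ and a white vertex is univalent, since we can slide that vertex along its edge.

We may therefore assume that every white vertex is connected to a black one. Let $E$ be the set of edges. The incidence map $\partial:\R^W\to\R^E$ is injective, so $r=|E|-|W|\geq0$. If $r=0$, then $\gamma$ is a forest with one black vertex in each tree. It is then one of the two exceptions, or $|S|\geq3$ and it has a univalent white vertex. So let $r>0$.

Rotate so that $L\subset\R^{n-2}$, and write a point of $\R^n$ as $(z,u)\in\R^{n-2}\times\R^2$. Black points have $u=0$. Let $Z$ be the manifold of pairwise distinct $z$-coordinates, normalized by a translation along $L$ and a dilation. Then $Z\times(\R^2)^W$ has full measure in $F_L(S)$, and $\beta$ is pulled back from $Z$. Let $(z_e,u_e)$ be the vector of an edge $e$, and put $w_e=u_e/|z_e|$. Up to a constant, the form of $e$ is
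\[
\mathrm{vol}_{S^{n-3}}(z_e/|z_e|)\wedge(1+|w_e|^2)^{-n/2}\,dw_e^1\wedge dw_e^2.
\]
Substitute
\[
(1+|w_e|^2)^{-n/2}=\mathrm{const}\int_0^\infty\lambda_e^{n/2-1}e^{-\lambda_e}e^{-\lambda_e|w_e|^2}\,d\lambda_e.
\]
The original integral converges absolutely and the kernels are positive, so we may integrate over the $\lambda_e$ last. For fixed $\lambda$, put $a_e=\sqrt{\lambda_e}/|z_e|$. The factors which involve $u$ are then, up to a constant, two copies of the form in Lemma \ref{square}, one for each coordinate of $\R^2$. Their fiber integral is a multiple of $\alpha\wedge\alpha=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{square}]
Locally on $Z$, choose matrices $\Phi$ and $\Psi$ whose columns are orthonormal bases of the image of $a\partial$ and of its orthogonal complement. After a linear change of fiber coordinates the map is $v=\Phi y$. Put $b=\Psi^Td\Phi$. Then $\Phi^Tdv=dy+\Phi^Td\Phi\,y$ and $\Psi^Tdv=by$, so
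\[
\alpha=\pm\int_{\R^W}e^{-|y|^2}\,(by)_1\wedge\dots\wedge(by)_r\,dy.
\]
The matrix $R=b\wedge b^T$ is antisymmetric, and its entries are $2$-forms. By Wick's formula, $\alpha$ vanishes for odd $r$ and is a constant multiple of the Pfaffian of $R$ for even $r$. It suffices to prove $\det R=0$.

Let $\Lambda$ be the diagonal matrix of the $1$-forms $d\log a_e$. Write $\Phi=a\partial c$ for a square matrix $c$. Since $\Psi^Ta\partial=0$, we get $b=\Psi^T\Lambda\Phi$. As $\Lambda\wedge\Lambda=0$,
\[
R=\Psi^T\Lambda(1-\Psi\Psi^T)\Lambda\Psi=-\Theta^2,\qquad\Theta=\Psi^T\Lambda\Psi.
\]
A positive even power of a matrix of $1$-forms has trace zero, by graded cyclicity of the trace. Hence $\operatorname{tr}R^m=0$ for all $m\geq1$, and Newton's identities give $\det R=0$.
\end{proof}

\subsection{The algebra $\G(U)$}

Write $\Omega^{or}_c$ for compactly supported forms twisted by the orientation line. No condition is imposed on the boundary.

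\begin{definition}
For $U\in\Op$, put
\[
\G(U)=\bigoplus_{k\geq0}\Bigl(\Omega_c^{or}(C_{[k]}(U))\otimes D_n([k])\Bigr)_{\Sigma_k},\qquad|\beta\otimes\Gamma|=|\beta|-jk+|\Gamma|.
\]
The product is $(\beta\otimes\Gamma)(\beta'\otimes\Gamma')=\pm(\beta\wedge\beta')\otimes(\Gamma\sqcup\Gamma')$, where the forms are pulled back along the proper map $C_{B\sqcup B'}(U)\to C_B(U)\times C_{B'}(U)$. Extension by zero makes $\G$ covariant in $U$. For a piece $P$ we write $\G(P)=\G(\Int P)$.
\end{definition}

Let $\Gamma$ have black vertices $B$ and white vertices $W$. We define one operator for each face in Section \ref{faces}.

For a colliding set $S$, let $\Gamma_S$ be the full subgraph on $S$. Let $\Gamma/S$ be obtained by deleting the edges of $\Gamma_S$ and merging its vertices. Suppose that $A=S\cap B$ is nonempty. Form the bundle over $C_{B/A}(U)$ with fiber $F_{\varphi(T_xM)}(S)$, where $x$ is the position of the merged vertex. Forgetting the white points maps this bundle to $C_B(U)$, so $\beta$ pulls back to it. Put
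\[
d_S(\beta\otimes\Gamma)=\pm\Bigl(\int_{F_{\varphi(T_xM)}(S)}\beta\wedge\omega_{\Gamma_S}\Bigr)\otimes\Gamma/S.
\]
If $A=\emptyset$, use the same formula with fiber $\FM_n(S)$.

For an escaping set $S$, let $\Gamma^\infty_S$ be the graph on $S\sqcup\{\ast\}$ formed by the edges which meet $S$, with their ends outside $S$ moved to $\ast$. Put
\[
d^\infty_S(\beta\otimes\Gamma)=\pm\Bigl(\int_{F_{\R^j}(S\sqcup\{\ast\})}\beta\wedge\omega_{\Gamma^\infty_S}\Bigr)\otimes(\Gamma\setminus S).
\]
Finally put $d_0(\beta\otimes\Gamma)=\pm d\beta\otimes\Gamma$ and
\[
d=d_0+\sum_Sd_S+\sum_Sd_S^\infty.
\]

The signs are those of Stokes' formula. More precisely, the ordering of $W$ orients the white directions, so $\beta\wedge\omega_\Gamma$ is a twisted form. Twisted forms are restricted to faces using the outward normal and are pushed forward without any choice. These two operations and the Koszul rule determine all signs.

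Theorem \ref{kontsevich}(1) and Lemma \ref{vanishing} give two simplifications.
\begin{itemize}
\item[(S1)] The sum of the $d_S$ with $|S\cap B|\leq1$ is the differential $\delta$ of $D_n(B)$.
\item[(S2)] The operator $d_S^\infty$ vanishes unless $S$ consists of isolated black vertices. Indeed, the second exception in Lemma \ref{vanishing} would need a univalent white vertex of $\Gamma$.
\end{itemize}
In particular, the graphs that occur in $d(\beta\otimes\Gamma)$ satisfy the conditions of $D_n$. The relation that double edges vanish is also respected: a double edge either persists or contributes the square of a volume form to the fiber integral.

\begin{prop}
$(\G(U),d)$ is a cdga.
\end{prop}

\begin{proof}
Regard escape as collision with an extra fixed vertex $\infty$, and write $F(S)$ for the fiber belonging to $S$. We have $d_0^2=0$. The other terms of $d^2$ are indexed by pairs $S,S'$ which are disjoint or nested, that is, by the corners of codimension two.

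A disjoint pair gives the terms $d_Sd_{S'}$ and $d_{S'}d_S$, both integrals over $F(S)\times F(S')$. A pair $S'\subsetneq S$ gives the term $d_{S/S'}d_{S'}$ and one term of $d_0d_S+d_Sd_0$. Indeed, by the fiberwise Stokes formula the latter is the sum of the integrals over the faces $F(S/S')\times F(S')$ of $F(S)$. In each case the two terms restrict one twisted form to one corner, through the two faces containing it. They have opposite signs, so $d^2=0$.

For the Leibniz rule we must show that a set $S$ meeting both $\Gamma$ and $\Gamma'$ contributes zero to the differential of a product. On the fiber, the integrand depends only on the separate shapes of the two parts of $S$. If $S$ collides, we can translate one part in at least $j\geq2$ directions, and at most one of them is trivial modulo translations and dilations. If $S$ escapes, we can dilate one part about $\ast$. In both cases the integrand has a null direction along the fiber.
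\end{proof}

\subsection{The twisted integrals}

Fix a smooth function $\chi:[0,\infty)\to[0,1]$ which is $1$ near $0$ and vanishes on $[1,\infty)$.

\begin{definition}\label{gauss}
For $\tau\in\mathcal{T}$, the \textit{twisted Gauss map} $G_\tau:\Conf_2(\R^n)\to S^{n-1}$ sends $(y,y')$ to the direction of
\[
\tau_{\chi(|y'-y|)}\Bigl(\frac{y+y'}2\Bigr)^{-1}(y'-y).
\]
Let $\omega^\tau_\Gamma$ be defined like $\omega_\Gamma$, with $G_\tau$ in place of the direction map. For a piece $P$, define $I:\G(P)\to\Omega_{dR}(\E(P))$ by the fiber integral
\[
I(\beta\otimes\Gamma)=\int_{C_{B,W}(f)}\beta\wedge\omega_\Gamma^\tau.
\]
\end{definition}

We have $G_\tau(y',y)=-G_\tau(y,y')$, so $I$ respects the relations on graphs. The map $G_\tau$ is the usual direction map when $|y'-y|\geq1$ or $|y+y'|$ is large. Hence it extends smoothly to the compactification and is standard near the faces at infinity. The integrand is smooth with compact support on each fiber.

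\begin{theorem}\label{cochain}
The map $I:\G(P)\to\Omega_{dR}(\E(P))$ is a map of cdgas, natural in $P$.
\end{theorem}

\begin{proof}
Naturality follows from the support condition on $\beta$, and multiplicativity from Fubini's theorem. Since $\omega^\tau_\Gamma$ is closed, Stokes' formula expresses $dI(\beta\otimes\Gamma)$ as $I(d_0(\beta\otimes\Gamma))$ plus the integrals over the faces.

Suppose that $S$ collides at $y\in\R^n$. The edges outside $\Gamma_S$ give the form $\omega^\tau_{\Gamma/S}$ on the base of the face. On an edge of $\Gamma_S$, the map $G_\tau$ is the direction of $\tau_1(y)^{-1}$ applied to the infinitesimal edge vector. Apply $\tau_1(y)^{-1}$, which has positive determinant, to the whole infinitesimal configuration. The forms of these edges become $\omega_{\Gamma_S}$.

If $S$ is white, the fiber remains $\FM_n(S)$. Otherwise $y=f(x)$ and $\tau_1(y)^{-1}df_x=\varphi_x$, so the fiber becomes $F_{\varphi(T_xM)}(S)$, compatibly with the maps to $C_B(U)$. The face therefore contributes $I(d_S(\beta\otimes\Gamma))$.

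If $S$ escapes, then $G_\tau$ is standard on all edges meeting $S$, and the face contributes $I(d_S^\infty(\beta\otimes\Gamma))$.
\end{proof}

\subsection{Plain graphs}\label{plainsection}

In this subsection $M=\R^j$ and $\varphi$ is standard. Let $D_n^\circ(B)\subset D_n(B)$ be spanned by the graphs without isolated black vertices.

\begin{definition}\cite{Yos2}
A \textit{plain graph} is a pair of graphs $\sigma\in D_j(B)$ and $\Gamma\in D_n^\circ(B)$, glued along an unlabeled set $B$. The edges of $\sigma$ are called \textit{solid}, all its vertices are called black, and the vertices in $B$ are given degree $-j$. The differential is the signed sum of the contractions of solid edges and of dashed edges with a white end. A result with a loop edge, or with two parallel edges of the same kind, is zero. The connected plain graphs span the complex $PGC_{n,j}$. All plain graphs span the free cdga $\Sym(PGC_{n,j})$.
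\end{definition}

Let $B'$ be the set of internal vertices of $\sigma$. The solid edges give a closed form $\eta_\sigma$ on the compact manifold $C_{B\sqcup B'}(\R^j)$, the product of the pullbacks of the volume form of $S^{j-1}$. Define an algebra map
\[
\kappa:\Sym(PGC_{n,j})\to\G(\R^j),\qquad(\sigma,\Gamma)\mapsto\eta_\sigma\otimes(\Gamma\sqcup B'),
\]
where $B'$ is added to $\Gamma$ as a set of isolated black vertices. Then $I\kappa$ is the Bott--Cattaneo--Rossi integral with $G_\tau$ on the dashed edges. It is the map called $I$ in Theorem \ref{long}.

\begin{proof}[Proof of Theorem \ref{long}(1)]
By Theorem \ref{cochain} it suffices to show that $\kappa$ is a cochain map. Since $\varphi$ is constant, the bundles defining $d_S$ are products, and $\omega_{\Gamma_S}$ is pulled back from the fiber. Lemma \ref{vanishing}, applied to the coefficients of $\beta$, gives a third simplification.
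\begin{itemize}
\item[(S3)] If $S$ has at least two black vertices, then $d_S$ vanishes unless $S$ is entirely black and spans no dashed edge.
\end{itemize}
For such a set $S$ and $\beta=\eta_\sigma$, the fiber integral is $\bigl(\int_{\FM_j(S)}\eta_{\sigma_S}\bigr)\eta_{\sigma/S}$. By Theorem \ref{kontsevich}(1), these terms are exactly the contractions of solid edges. By (S2), an escaping set must lie in $B'$. Its vertices have valence at least three in $\sigma$, so its term vanishes by Theorem \ref{kontsevich}(1). The remaining terms contract dashed edges, by (S1).
\end{proof}

\section{Completeness of the integrals}\label{completeness}

\subsection{Comparison with the Taylor tower}

The algebra $\G(U)$ is the filtered union of the $\G(P)$ with $P\subset U$, so $\langle\G(U)\rangle\simeq\holim_P\langle\G(P)\rangle$. With this identification, Theorem \ref{cochain} gives a natural map $Y(U)\to\langle\G(U)\rangle$. Put
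\[
A_k(U)=\hocolim_{V\in\Op_k(U)}\G(V),\qquad A_k=A_k(\Int M),
\]
the homotopy colimit being formed in cdgas. Then $\langle A_k(-)\rangle\simeq T_k\langle\G(-)\rangle$. We obtain a map of towers $T_k\Kbar(M)\to\langle A_k\rangle$, compatible with the map $\E(M)\to\langle\G(M)\rangle$ adjoint to $I$.

\begin{theorem}[Theorem \ref{intromain}]\label{main}
Let $M$ be compact or long, with any formal immersion.
\begin{itemize}
\item[(1)] We have $\G(M)\simeq\hocolim_kA_k$, and each map $T_k\Kbar(M)\to\langle A_k\rangle$ is a real completion.
\item[(2)] Suppose that $M$ is built from a collar of $M_\infty$ with handles of index at most $n-3$, as is the case when $n-j\geq3$. Then $\E(M)\to\langle\G(M)\rangle$ is a real completion.
\end{itemize}
\end{theorem}

We deduce the theorem from two propositions.

\begin{prop}\label{balls}
The functor $\G$ takes isotopy equivalences in $\Op_\infty$ to quasi-isomorphisms. For $V\in\Op_\infty$, the map $Y(V)\to\langle\G(V)\rangle$ is a real completion.
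\end{prop}

\begin{prop}\label{descent}
For every $U\in\Op$, the algebra $\G(U)$ is the homotopy colimit in cdgas of the $\G(V)$ with $V\in\Op_\infty(U)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
(1) The first assertion follows from Proposition \ref{descent}. For the second, consider the sets $U\in\Op$ which are diffeomorphic, relative to $M_\infty$, to the interior of a collar with finitely many handles attached. We show that $T_kY(U)\to\langle A_k(U)\rangle$ is a real completion. As in \cite[Section 5]{Wei}, we use induction on the largest index of a handle, and then on the number of handles of that index.

If $U\in\Op_k$, apply Theorem \ref{calculus}(1) and Proposition \ref{balls}. If $U$ has only $0$-handles and more than $k$ of them, let $Z_0,\dots,Z_k$ be $k+1$ of the balls. Otherwise let $Z_0,\dots,Z_k$ be parallel cocores of one handle of the largest index. Removing any nonempty collection of the $Z_i$ gives a set which precedes $U$ in the induction. By Theorem \ref{calculus}(2), both sides at $U$ are iterated homotopy pullbacks of their values on these sets. Lemma \ref{pullback} completes the induction.

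(2) Fix a base point of $\E(M)$. By Theorem \ref{calculus}(3), the tower $\pi_iT_k\Kbar(M)$ is eventually constant with value $\pi_i\E(M)$. This gives property (a). By (1), the tower $\pi_i\langle A_k\rangle$ is eventually constant with value $\pi_i\E(M)\otimes\R$ for $i\geq1$. Since $\langle\G(M)\rangle\simeq\holim_k\langle A_k\rangle$, the Milnor sequence gives (b). For large $k$ the composite $\pi_0\E(M)\to\pi_0\langle\G(M)\rangle\to\pi_0\langle A_k\rangle$ has finite fibers, which gives (c).
\end{proof}

\subsection{Unions of balls}

Filter $\G(U)$ by the number of black vertices. This is an increasing exhaustive filtration by subcomplexes. By (S1), its graded pieces are
\begin{equation}\label{graded}
\bigl(\Omega^{or}_c(C_{[k]}(U))\otimes D_n([k])\bigr)_{\Sigma_k},
\end{equation}
with the differential of a tensor product.

\begin{proof}[Proof of Proposition \ref{balls}]
Let $V$ consist of a collar and balls $V_1,\dots,V_m$. Choose a compactly supported density $\mu_i$ of integral one on each $V_i$. For $J\subset[m]$, let $\mu_J$ be the product of the $\mu_i$ with $i\in J$, placed on the component $\prod_{i\in J}V_i$ of $C_J(V)$. By (S1),
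\[
N=\bigoplus_{J\subset[m]}\mu_J\otimes D_n(J)
\]
is a subcomplex of $\G(V)$ with differential $\delta$.

We claim that $N\to\G(V)$ is a quasi-isomorphism. Let $\Delta\subset(V^+)^k$ be the set where two points coincide or one equals $\infty$. Poincar\'e--Lefschetz duality and excision give
\[
H^{jk-q}\bigl(\Omega^{or}_c(C_{[k]}(V))\bigr)\cong H_q\bigl(C_{[k]}(V),\partial C_{[k]}(V)\bigr)\cong H_q\bigl((V^+)^k,\Delta\bigr).
\]
Identify each component of $V^+$ with $\R^j$, placing $\infty$ at the origin. Each component of $(V^+)^k$ is then a vector space, which $\Delta$ meets in a union of linear subspaces. If this union is nonempty, it is contractible and the component contributes nothing. It is empty exactly when the $k$ points lie in distinct balls $V_i$. Such a component contributes one class, represented by a product of the $\mu_i$. The claim follows from \eqref{graded}. An isotopy equivalence $V\subset V'$ preserves $N$, so the first assertion of the proposition follows as well.

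We may now replace $V$ by a piece $P\subset V$ made of a closed collar and $m$ closed balls whose interiors contain the supports of the $\mu_i$. Let $P_J$ consist of the collar and the balls indexed by $J$. The differential does not change the set of balls occupied by black points. Discarding the components of $C_B(\Int P)$ with a point outside $P_J$ is therefore a cdga map $\G(P)\to\G(P_J)$. Composing with $I$ gives a cdga map
\begin{equation}\label{product}
\G(P)\longrightarrow\prod_{J\subset[m]}\Omega_{dR}(\E(P_J)).
\end{equation}

By Lemma \ref{modellemma} and shrinking of the balls, evaluation at their centers is a weak equivalence from $\E(P_J)$ to $\Conf_J(\R^n\setminus M_\infty)$. The latter is equivalent to $\Conf_J(\R^n)$, because $\R^n\setminus M_\infty$ is open and star-shaped.

Let $\Gamma\in D_n(J)$ be a cocycle. Integrating $\omega^\tau_\Gamma$ over the white vertices gives a form on $\Conf_J(\R^n)\times\mathcal{T}$, which is closed by the proof of Theorem \ref{cochain}. At $\tau=1$ it is the form of Theorem \ref{kontsevich}(2). The form $I(\mu_J\otimes\Gamma)$ is obtained by pulling it back and averaging over the positions in the balls. Since $\mathcal{T}$ and the balls are contractible, $\Gamma\mapsto I(\mu_J\otimes\Gamma)$ induces an isomorphism $H^\ast(D_n(J))\to H^\ast(\E(P_J))$.

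The summand of $N$ indexed by $J$ maps to zero in the factor $J'$ unless $J\subset J'$. Thus \eqref{product} is triangular on cohomology with invertible diagonal entries, and it is a quasi-isomorphism. The realization of a finite product of cdgas is the disjoint union of the realizations, because a map to $\R$ sends exactly one of the idempotents to $1$. So $\E(P)\to\langle\G(P)\rangle$ is the map $\E(P)\to\langle\Omega_{dR}(\E(P))\rangle$ followed by the inclusion of a component. It is a real completion, since $\Conf_{[m]}(\R^n)$ is simply connected and of finite type.
\end{proof}

\subsection{From balls to manifolds}

\begin{proof}[Proof of Proposition \ref{descent}]
We first show that, for every $p\geq0$, the map
\begin{equation}\label{tensor}
\hocolim_{V\in\Op_\infty(U)}\G(V)^{\otimes p}\longrightarrow\G(U)^{\otimes p}
\end{equation}
is a quasi-isomorphism, the homotopy colimit being formed in cochain complexes. Filter by the total number of black vertices. By \eqref{graded} and the K\"unneth theorem, it suffices to prove the same for the functors
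\[
V\mapsto\Omega_c^{or}(Z(V)),\qquad Z(V)=C_{B_1}(V)\times\dots\times C_{B_p}(V).
\]
Each $Z(V)$ is open in $Z(U)$. In a fixed form degree, consider the augmented bar complex
\[
\cdots\to\bigoplus_{V_0\subset V_1}\Omega^{or}_c(Z(V_0))\to\bigoplus_{V_0}\Omega^{or}_c(Z(V_0))\to\Omega^{or}_c(Z(U))\to0.
\]
It consists of the compactly supported sections of a complex of sheaves of $C^\infty$-modules on $Z(U)$, each a sum of extensions by zero. On such sheaves the functor of compactly supported sections is exact, so we may check exactness on stalks.

The stalk at $z$ is a vector space tensored with the augmented chain complex of the poset $\{V\in\Op_\infty(U)\mid z\in Z(V)\}$. The condition $z\in Z(V)$ says that $V$ contains a given finite set. A thin collar together with small balls around the points outside $M_\infty$ satisfies it, and can be chosen inside any two sets which satisfy it. The poset is thus nonempty and directed downward, hence contractible. This proves \eqref{tensor}.

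Let $\Sym^{\circ q}$ be the $q$-fold iterate of the free cdga functor on complexes. In characteristic zero it preserves quasi-isomorphisms and is a direct sum of natural retracts of tensor powers. So \eqref{tensor} also holds with $\Sym^{\circ q}\G$ in place of $\G^{\otimes p}$. The free functor carries homotopy colimits of complexes to homotopy colimits of cdgas. Hence, for every $q\geq0$, the algebra $\Sym^{\circ(q+1)}\G(U)$ is the homotopy colimit in cdgas of the $\Sym^{\circ(q+1)}\G(V)$.

Every cdga $A$ is naturally the homotopy colimit of its simplicial bar resolution $q\mapsto\Sym^{\circ(q+1)}A$. Interchanging the homotopy colimits over $q$ and $V$ proves the proposition.
\end{proof}

\subsection{Long embeddings}\label{longsection}

We return to $M=\R^j$. One more step is needed to pass from $\G(\R^j)$ to plain graphs.

\begin{prop}\label{plain}
The map $\kappa:\Sym(PGC_{n,j})\to\G(\R^j)$ is a quasi-isomorphism.
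\end{prop}

\begin{proof}[Proof of Theorem \ref{long}(2) and (3)]
The algebra $\Sym(PGC_{n,j})$ is free on a complex. It is therefore cofibrant, and its indecomposables at any augmentation $\varepsilon$ are $PGC_{n,j}$. The $i$-th homotopy group of its realization is $H^i(PGC_{n,j})^\vee$ for all $i\geq0$, and a class $x\in\pi_i\E(\R^j)$ maps to the functional $h\mapsto\int_xI(h)$.

Indecomposables commute with homotopy colimits. Proposition \ref{plain} and Theorem \ref{main}(1) give
\[
H^i(PGC_{n,j})\cong\colim_kH^i(Q_\varepsilon A_k).
\]
For $i\geq2$, the terms on the right are $\Hom(\pi_iT_k\Kbar_{n,j},\R)$, by \eqref{pi} and Theorem \ref{main}(1). For $i=1$, this group of homomorphisms is the kernel of the cobracket on $H^1(Q_\varepsilon A_k)$. The cobracket vanishes in the colimit, since the differential of $\Sym(PGC_{n,j})$ is linear. So the colimit of the kernels is the whole colimit, and (2) follows.

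Let $n-j\geq3$. Perfectness of the pairing and the statement on components follow from Theorem \ref{main}(2). The unknot component is an $H$-space under concatenation and has finite type. Its real cohomology is therefore freely generated by any graded subspace dual to its homotopy groups. The image of $H^{>0}(PGC_{n,j})$ is such a subspace.
\end{proof}

\begin{proof}[Proof of Proposition \ref{plain}]
Filter both sides by the number of black vertices which carry a dashed edge. For a finite set $B$, let
\[
\mathcal{R}(B)=\bigoplus_{m\geq0}\Omega^{or}_c\bigl(C_{B\sqcup[m]}(\R^j)\bigr)_{\Sigma_m}.
\]
Its differential is the sum of $d_0$, the $d_S$ with $|S\cap B|\leq1$, and the $d_S^\infty$ with $S\subset[m]$. By (S1)--(S3), the graded pieces of $\kappa$ are obtained from the maps
\[
D_j(B)\to\mathcal{R}(B),\qquad\sigma\mapsto\eta_\sigma,
\]
by tensoring with $D_n^\circ(B)$ and taking coinvariants. Here we suppress the shift and the orientation line belonging to $B$. It suffices to show that these maps are quasi-isomorphisms.

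Restricting over the interior of $C_B(\R^j)$ and integrating over the points of $[m]$ gives a map $\rho:\mathcal{R}(B)\to\Omega_{dR}(\Conf_B(\R^j))$. It is a cochain map, since the faces of the fiber are exactly those in the differential. Its composite with $\sigma\mapsto\eta_\sigma$ is the quasi-isomorphism of Theorem \ref{kontsevich}(2). Its restriction to the summand $m=0$ is also a quasi-isomorphism. So it remains to show that the inclusion of this summand in $\mathcal{R}(B)$ is one.

Filter $\mathcal{R}(B)$ by $m$. The $E_1$-page is the sum of the finite-dimensional spaces $H^\ast(\Conf_{B\sqcup[m]}(\R^j))_{\Sigma_m}$, with the action twisted by orientation. These are spanned by the classes of solid graphs. On such a class, $d_1$ contracts an edge with an end in $[m]$ (a collision) or removes a univalent vertex of $[m]$ (an escape).

The homology of these configuration spaces is the Poisson operad with bracket of degree $j-1$ \cite{Coh}, and the dual of the $E_1$-page is its operadic twist \cite{DW}. Explicitly, take the free unital Poisson algebra on generators $x_b$ of degree $0$, for $b\in B$, and one generator $t$ of degree $-j$. The dual is the part linear in each $x_b$, with $m$ counting the occurrences of $t$. Collisions are dual to the derivation
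\[
\xi(x_b)=[t,x_b],\qquad\xi(t)=\tfrac12[t,t],
\]
and escapes are dual to $[t,-]$. Up to sign the differential is $[t,-]-\xi$, which is the derivation with $x_b\mapsto0$ and $t\mapsto\frac12[t,t]$.

The free Lie algebra $\mathfrak{t}$ on $t$ has basis $t,[t,t]$ and is acyclic. The free Lie algebra on $t$ and the $x_b$ is an extension of $\mathfrak{t}$ by the free Lie algebra on $U(\mathfrak{t})\otimes\R^B$. Since $U(\mathfrak{t})\simeq\R$, its homology is the free Lie algebra on the $x_b$. The free Poisson algebra is the symmetric algebra on the free Lie algebra, so its homology is its part with $m=0$. Thus the $E_2$-page is $H^\ast(\Conf_B(\R^j))$, concentrated in $m=0$, as required.
\end{proof}

\end{document}
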